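\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{ownTheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{hypotheses}[theorem]{Hypotheses}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dn}{^{\downarrow}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}

\title[Hierarchies and Long Dehn Fillings]{Hierarchies and Long Dehn Fillings for Relatively Hyperbolic Virtually Special Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

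\begin{abstract}
Einstein showed that a relatively hyperbolic virtually compact special group virtually has a quasiconvex hierarchy ending in its peripheral subgroups. We prove the converse when the peripheral subgroups are virtually compact special, for a much wider class of hierarchies. We also construct a hierarchy whose edge groups avoid every virtually abelian peripheral subgroup. The same methods extend the Malnormal Special Quotient Theorem in two directions: the peripheral quotients may be arbitrary virtually compact special groups, and along virtually abelian peripheral subgroups every sufficiently long filling is allowed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background, History and Motivation}

A group is \textbf{virtually compact special} if it has a finite index subgroup that is the fundamental group of a compact special cube complex in the sense of Haglund and Wise \cite{HW08}. Agol's theorem that cocompactly cubulated hyperbolic groups have this property \cite{Agol} rests on two results of Wise. The first is the Quasiconvex Hierarchy Theorem, whose hard direction is the following.

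\begin{theorem}[{\cite[Theorem 13.3]{Wise}}]\label{T:Wise}
A hyperbolic group that splits as a finite graph of virtually compact special groups with quasiconvex edge groups is virtually compact special.
\end{theorem}

The second is the Malnormal Special Quotient Theorem (MSQT) \cite[Theorem 12.2]{Wise}. Einstein carried the MSQT, and the existence of hierarchies, over to relatively hyperbolic groups. The terminology is recalled in Sections~\ref{S:geometry} and~\ref{S:prelim}.

\begin{theorem}[{\cite[Theorems 1 and 2]{Ein}}]\label{T:Ein}
Let $G$ be virtually compact special and hyperbolic relative to $\mc P=\{P_1,\dots,P_m\}$.
\begin{enumerate}
\item A finite index subgroup $(G_0,\mc P_0)$ has a malnormal, quasiconvex, fully $\mc P_0$--elliptic hierarchy terminating in peripheral and trivial subgroups.
\item There are finite index subgroups $\dot P_i\le P_i$ so that every peripherally finite filling $G(N_1,\dots,N_m)$ with $N_i\le\dot P_i$ is hyperbolic and virtually compact special.
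\end{enumerate}
\end{theorem}

Three questions remain. The first is whether a hierarchy forces virtual specialness. Oreg\'on-Reyes \cite{OR} and Groves--Manning \cite{GM22} extended Agol's theorem to relatively hyperbolic groups, and \cite{OR} contains a hierarchy theorem, but these results start from a proper cocompact cubulation. Wise treats certain splittings of groups with virtually abelian peripheral subgroups in \cite[Chapters 15 and 17]{Wise}.

The second question is which quotients $P_i/N_i$ can be allowed. Virtually special \emph{hyperbolic} quotients are handled in \cite[Section 2]{AGM} and \cite[Section 4]{GM22}.

The third, raised by Agol and by Wise for hyperbolic $G$, is whether the condition $N_i\le \dot P_i$ can be replaced by the condition that $N_i$ avoid a finite set. Lubotzky, Manning and Wilton \cite{LMW} showed that it cannot when the $P_i$ are free of large rank; see \cite{MR} for related examples with surface groups.

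Our first result strengthens Theorem~\ref{T:Ein}(1) and makes it a characterization. Call a hierarchy \textbf{peripherally separable} if, for each edge or vertex group $H$ and each peripheral subgroup $P$, the finite index subgroups of $H\cap P$ are separable in $P$.

\begin{ownTheorem}\label{T:main}
For a relatively hyperbolic group pair $(G,\mc P)$, the following are equivalent.
\begin{enumerate}
\item $G$ is virtually compact special.
\item Each $P\in\mc P$ is virtually compact special, and a finite index subgroup of $G$ has a peripherally separable quasiconvex hierarchy with virtually compact special terminal groups.
\item Each $P\in\mc P$ is virtually compact special, and a finite index subgroup $(G_0,\mc P_0)$ has a malnormal, quasiconvex, fully $\mc P_0$--elliptic hierarchy, terminating in peripheral and trivial subgroups, whose edge groups meet every virtually abelian peripheral subgroup trivially.
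\end{enumerate}
\end{ownTheorem}

No malnormality, ellipticity or cubulation is assumed in (2). All subgroups of a finitely generated virtually abelian group are separable, so Theorem~\ref{T:Wise} extends to that setting with no extra hypothesis.

\begin{cor}
Let $G$ be hyperbolic relative to virtually abelian subgroups. If $G$ splits as a finite graph of virtually compact special groups with undistorted edge groups, then $G$ is virtually compact special.
\end{cor}

The next result settles the second question, and answers the third positively for virtually abelian peripheral subgroups.

\begin{ownTheorem}\label{T:msqt}
Let $G$ be virtually compact special and hyperbolic relative to $\{P_1,\dots,P_m\}$. There are a finite set $\mf B\subseteq G\setminus\{1\}$ and finite index subgroups $\dot P_i\lhd P_i$, with $\dot P_i=P_i$ whenever $P_i$ is virtually abelian, so that the following holds. If $N_i\lhd P_i$, $N_i\le\dot P_i$ and $N_i\cap\mf B=\emptyset$ for all $i$, then $G(N_1,\dots,N_m)$ is virtually compact special if and only if every $P_i/N_i$ is.
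\end{ownTheorem}

\begin{cor}\label{C:powers}
\begin{enumerate}
\item If $G$ is virtually compact special and hyperbolic relative to virtually abelian subgroups, then all sufficiently long fillings of $G$ are virtually compact special.
\item Let $G$ be a torsion-free hyperbolic virtually compact special group and let $g\ne1$. For all sufficiently large $n$, the group $G/\langle\!\langle g^n\rangle\!\rangle$ is virtually compact special, and $g$ has order exactly $n$ in some finite quotient of $G$.
\end{enumerate}
\end{cor}

The MSQT gives (2) only for multiples of a fixed integer. Part (1) applies, for example, to right-angled reflection groups of finite covolume in $\mathbb H^n$.

Theorems~\ref{T:main} and~\ref{T:msqt} come from two results of independent interest. The first produces many codimension--$1$ subgroups without parabolics. For cusped hyperbolic $3$--manifolds, such subgroups are supplied by the ubiquitous surfaces of Cooper--Futer \cite{CF} and Kahn--Wright \cite{KW}. Walls are defined in Section~\ref{S:walls}.

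\begin{ownTheorem}\label{T:ubiq}
Let $G$ be virtually compact special and hyperbolic relative to virtually abelian subgroups, with cusped space $X$. Let $Z_+,Z_-\subseteq X$ be disjoint nonempty sets of vertices so that the Gromov products $(z_+|z_-)_1$, for $z_\pm\in Z_\pm$, are bounded. Then there is a convex cocompact wall $A$ with $Z_+\subseteq A$ and $Z_-\cap A=\emptyset$.
\end{ownTheorem}

The second is a converse to the MSQT. Note that it allows $N_i=1$.

\begin{ownTheorem}\label{T:undo}
For every relatively hyperbolic group pair $(G,\mc P)$ there is a finite set $\mf B\subseteq G\setminus\{1\}$ with the following property. Suppose that a peripherally finite filling $G(M_1,\dots,M_m)$ with $M_i\cap\mf B=\emptyset$ is virtually compact special. Then so is every filling $G(N_1,\dots,N_m)$ for which $N_i\le M_i$ and $P_i/N_i$ is virtually compact special for all $i$.
\end{ownTheorem}

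Two points are left open. We do not know whether peripheral separability can be dropped from Theorem~\ref{T:main}(2). Also, \cite{LMW} shows that one cannot take $\dot P_i=P_i$ for all $i$ in Theorem~\ref{T:msqt}, but we do not show that every peripheral group that is not virtually abelian occurs in such a counterexample.

\subsection{Outline}
Sections~\ref{S:geometry} and~\ref{S:prelim} collect background and prove two local criteria for quasiconvexity. Section~\ref{S:walls} explains how to obtain virtual specialness from a family of walls, following Sageev \cite{Sageev}, Bergeron--Wise \cite{BW} and Hruska--Wise \cite{HrW}.

Section~\ref{S:ubiq} proves Theorem~\ref{T:ubiq}. Boundedly many sparse families of hyperplanes cut every cusp into bounded pieces, and the wall is assembled from the faces of one complementary chamber. Cutting cusps into bounded pieces is the idea behind the $3$--dimensional constructions in \cite{BC,CF}.

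Section~\ref{S:undo} proves Theorem~\ref{T:undo} by lifting walls from a filling. As in \cite{GM22}, walls are handled through crossing numbers modulo $2$. Section~\ref{S:hier} proves Theorem~\ref{T:main}, and Section~\ref{S:msqt} proves Theorem~\ref{T:msqt}.

\section{Relatively Hyperbolic Geometry}\label{S:geometry}

\subsection{Cusped spaces}
Throughout, $G$ is finitely generated and hyperbolic relative to finitely generated, possibly finite, subgroups $\mc P=\{P_1,\dots,P_m\}$. Their conjugates are the \textbf{peripheral subgroups}. Let $\Gamma$ be the Cayley graph for a finite generating set that contains generators of each $P_i$.

The \textbf{cusped space} $X$ of \cite{GM08} is obtained by attaching to each coset $gP_i$ a \textbf{horoball} $B$ with vertex set $gP_i\times\{0,1,2,\dots\}$. Vertical edges join $(x,n)$ to $(x,n+1)$, and horizontal edges join $(x,n)$ to $(y,n)$ when $0<d_{P_i}(x,y)\le2^n$. The number $n$ is the \textbf{depth}, and $B_{\ge D}$ is the part of $B$ of depth at least $D$. The graph $X$ is locally finite and hyperbolic, and $G$ acts freely on its vertices. Subsets of $X$ are sets of vertices, and $\N_r$ denotes the closed $r$--neighborhood. For $M\subseteq G$, let $M\dn$ be the union of $M$ with all vertical rays that start in $M$.

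We take the hyperbolicity constant to be an integer $\delta\ge1$ so large that:
\begin{itemize}
\item triangles are $\delta$--thin, $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$, and $(x|y)_w\le d(w,[x,y])\le(x|y)_w+\delta$;
\item cycles of length at most $20\delta$ generate $H_1(X;\Z/2)$;
\item $B_{\ge D}$ is convex for $D\ge2\delta$ \cite[Lemma 3.26]{GM08}.
\end{itemize}
The union $\Hull(S)$ of all geodesics with endpoints in $S$ is then $2\delta$--quasiconvex.

A subgroup is \textbf{cofinite} on a set if it preserves the set and has finitely many orbits on it. Two elementary facts are used repeatedly. If $H,H'$ are cofinite on $S,S'\subseteq X$, then $H\cap H'$ is cofinite on $S\cap S'$. If $H$ is cofinite on $S$ and preserves a partition of $S$, then the stabilizer of each block is cofinite on that block.

A subgroup $H$ is \textbf{relatively quasiconvex} if it is cofinite on $\Hull(H)\cap G$, and \textbf{convex cocompact} if it is cofinite on $\Hull(H)$. It is \textbf{full} if it meets each peripheral subgroup in a finite or finite index subgroup. ``Undistorted'' always includes finite generation.

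\begin{proposition}[{\cite{Hruska}, \cite{Osin06}, \cite[Proposition A.6]{MMP}}]\label{P:qc}
Undistorted subgroups are relatively quasiconvex, and so is the intersection of two relatively quasiconvex subgroups. Let $H$ be relatively quasiconvex.
\begin{enumerate}
\item $H$ is hyperbolic relative to finitely many representatives of its infinite intersections with peripheral subgroups. These are finitely generated if and only if $H$ is. If they are undistorted in their peripheral subgroups, then $H$ is undistorted.
\item If $H$ is cofinite on $S$, then it is cofinite on the part of $\Hull(S)$ of depth at most $d$, for every $d$.
\item $H$ is convex cocompact if and only if it meets every peripheral subgroup in a finite group.
\end{enumerate}
\end{proposition}

For a horoball $B$ and $x\notin B$, let $\pr_B x$ be a nearest vertex of $B$, chosen $G$--equivariantly. For $x\in B$, let $\pr_Bx$ be the vertex of depth $0$ above $x$.

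\begin{lemma}\label{L:proj}
There is a nondecreasing function $\theta$, depending only on $\delta$, so that the following hold for each horoball $B$ on a coset $gP_i$, with $\pr=\pr_B$.
\begin{enumerate}
\item $d_{P_i}(x,y)\le\theta(d(x,y))$ for $x,y\in gP_i$.
\item If $x\notin B$, and either $y\in B$ or $d(\pr x,\pr y)>\theta(0)$, then $[x,y]$ passes within $\theta(0)$ of $\pr x$.
\item If $d(x,y)\le t$ and $x\notin B_{>t}$, then $d(\pr x,\pr y)\le\theta(t)$.
\item If $z\in[x,y]$ and $z\notin B_{>t}$, then $\pr z$ is within $\theta(t)$ of $\pr x$ or of $\pr y$.
\item If $B'\ne B$ is a horoball, then $\pr(B')$ has diameter at most $\theta(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Convexity of $B_{\ge2\delta}$ gives (1) and shows that $B$ is quasiconvex. Items (2) and (3) are then the usual properties of nearest point projection. For (4), each $x$ starts a geodesic ray that runs to $\pr x$ (if $x\notin B$) and then descends vertically. The rays from $x$ and $y$ come within distance $1$ of each other, so $z$ is within $2\delta+1$ of one of them, and (3) applies. For (5), a geodesic between points with distant projections goes deep into $B$ by (2), whereas a geodesic with endpoints in $B'$ stays near $B'$.
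\end{proof}

\subsection{Two local criteria for quasiconvexity}

\begin{lemma}\label{L:chain}
Given $\delta,\kappa,n$, there is a constant $c$ with the following property. Let $S_1,\dots,S_k\subseteq X$ be $\kappa$--quasiconvex with $d(S_j,S_{j+1})\le1$, and suppose that every ball of radius $c$ meets at most $n$ of them. Then $\bigcup S_j$ is $c$--quasiconvex.
\end{lemma}

\begin{proof}
Put $a=(4n+2)\delta$ and $c=2a+\delta+\kappa+3$. Two points of $\bigcup S_j$ are joined by a broken geodesic $\gamma$ with at most two pieces for each $j$, both lying in $\N_{\kappa+1}(S_j)$. A ball of radius $2a+\delta+2$ therefore meets at most $2n$ pieces. Fix a vertex $z$. We claim that for every integer $t$:
\[
\text{if a subpath of $\gamma$ from $x$ to $y$ stays at distance at least $t$ from $z$, then }(x|y)_z\ge t-a.
\]
This is vacuous for large $t$ and trivial for $t\le a$. Suppose that it holds for $t+a$ and fails for $t$. Shorten the offending subpath so that $y$ is its first vertex with $(x|y)_z<t-a$. Every vertex $w$ of the subpath now has $(x|w)_z\ge t-a-1$. Those with $d(z,w)<t+a$ thus lie within $2a+1+\delta$ of the point of $[z,x]$ at distance $t-a-1$ from $z$, so they lie on at most $2n$ pieces.

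The subpath is therefore a concatenation of at most $4n+1$ paths, each of which is a geodesic or stays at distance at least $t+a$ from $z$. The endpoints of each have Gromov product at least $t-\delta$. Hence $(x|y)_z\ge t-(4n+1)\delta$, a contradiction.

If $z$ lies on a geodesic joining the ends of $\gamma$, the claim gives $d(z,\gamma)\le a$.
\end{proof}

A \textbf{$\rho$--component} of a set is a class of the equivalence relation generated by $d(x,y)\le\rho$.

\begin{lemma}\label{L:local}
Let $\rho\ge4\kappa+20\delta$. Suppose that every geodesic of length at most $\rho$ with endpoints in $T\subseteq X$ lies in $\N_\kappa(T)$. Then each $\rho$--component $S$ of $T$ is $(\kappa+2\delta)$--quasiconvex.
\end{lemma}

\begin{proof}
The set $S$ satisfies the same hypothesis. Let $x,y,y'\in S$ with $d(y,y')\le\rho$, and suppose that $[x,y]\subseteq\N_{\kappa+2\delta}(S)$. By induction it suffices to prove the same for $[x,y']$. Thin triangles give $[x,y']\subseteq\N_\mu(S)$ with $\mu=\kappa+3\delta$. Given $z\in[x,y']$, move a distance $\mu+2\delta+1$ along $[x,y']$ in each direction, stopping early at an endpoint. Let $s_\pm\in S$ be nearest to the two points reached. Then $z$ is within $2\delta$ of $[s_-,s_+]$, and $d(s_-,s_+)\le4\mu+4\delta+2\le\rho$.
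\end{proof}

\subsection{Group theoretic Dehn filling}
Given $N_i\lhd P_i$, the \textbf{filling} $\bar G=G(N_1,\dots,N_m)$ is the quotient of $G$ by the normal closure $K$ of the $N_i$. It is \textbf{peripherally finite} if every $P_i/N_i$ is finite. A statement holds for \textbf{all sufficiently long} fillings if it holds whenever the $N_i$ avoid a certain finite subset of $G\setminus\{1\}$. We write $\pi$ for the maps $G\to\bar G$ and $X\to\bar X=K\backslash X$.

A filling is \textbf{$R$--long} if every nontrivial element of $K$ moves every vertex of depth at most $R$ a distance greater than $R$. In that case $d(\pi x,\pi y)=d(x,y)$ whenever $y$ has depth at most $R$ and $d(x,y)\le R/2$.

\begin{theorem}[{\cite{Osin07,GM08}, see \cite[Section 2]{GM21}}]\label{T:fill}
The constant $\delta$ can be chosen so that, for each $R$, all sufficiently long fillings have the following properties. The filling is $R$--long, $K\cap P_i=N_i$, the pair $(\bar G,\{P_i/N_i\})$ is relatively hyperbolic with cusped space $\bar X$, and $\delta$ is a hyperbolicity constant for $\bar X$.
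\end{theorem}

\begin{theorem}[{\cite[Propositions 4.5 and 4.6]{GM21}}]\label{T:wide}
Let $H$ be relatively quasiconvex, with induced peripheral subgroups $c_jD_jc_j^{-1}$ where $D_j\le P_{i(j)}$. There is a finite set $\mf S\subseteq G\setminus\{1\}$ with the following property. Suppose that the $N_i$ avoid $\mf S$ and that $\mf S\cap D_jN_{i(j)}\subseteq D_j$ for all $j$. Then $\pi(H)$ is relatively quasiconvex in $\bar G$, and it is isomorphic to the filling of $H$ with kernels $c_j(D_j\cap N_{i(j)})c_j^{-1}$.
\end{theorem}

\section{Hierarchies and Special Cube Complexes}\label{S:prelim}

\subsection{Hierarchies}
A \textbf{hierarchy} of length $0$ for $G$ consists of $G$ alone, which is then a \textbf{terminal group}. A hierarchy of length $n$ is a splitting of $G$ as a finite graph of groups, possibly trivial, together with a hierarchy of length $n-1$ for each vertex group.

A hierarchy is \textbf{quasiconvex} if all edge groups at all levels are undistorted in $G$. The vertex groups are then undistorted as well \cite[Section 3.2]{Ein}. It is \textbf{malnormal} if all edge groups are malnormal in $G$. It is \textbf{fully $\mc P$--elliptic} if two conditions hold. First, a peripheral subgroup contained in a vertex group is elliptic in the splitting of that vertex group. Second, each edge group contains every peripheral subgroup that it meets in an infinite group.

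\begin{observation}\label{O:full}
In a fully $\mc P$--elliptic hierarchy, each vertex group contains every peripheral subgroup that it meets in an infinite group.
\end{observation}

Indeed, let $V'$ be the stabilizer of a vertex $v$ in the splitting of $V$, and let $P\cap V'$ be infinite. By induction $P\le V$, so $P$ fixes a vertex $w$. Each edge between $v$ and $w$ is fixed by $P\cap V'$, and hence by $P$.

\subsection{Special cube complexes}
Let $G$ act geometrically on a CAT$(0)$ cube complex $\tilde Y$. The action is \textbf{virtually special} if a finite index subgroup acts freely with special quotient. A subgroup is \textbf{cubically convex} if it acts cocompactly on a nonempty convex subcomplex. By passing to cubical neighborhoods, this subcomplex may be taken to contain any given finite set. Cubical convexity is invariant under conjugation and commensurability, and it holds for finite subgroups and hyperplane stabilizers.

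\begin{theorem}\label{T:special}
Suppose that the action of $G$ on $\tilde Y$ is geometric and virtually special.
\begin{enumerate}
\item Cubically convex subgroups are undistorted, separable and virtually compact special \cite{HW08}. A product of two of them is separable \cite[Theorem A.1]{OR}.
\item If $G$ is relatively hyperbolic, then full relatively quasiconvex subgroups are cubically convex \cite[Theorem 1.1]{SW}.
\end{enumerate}
\end{theorem}

In particular, the peripheral subgroups of a virtually compact special group are virtually compact special.

\begin{theorem}[{\cite[Theorem A]{GM22}, \cite[Theorem 1.2]{OR}}]\label{T:GM}
Let $(G,\mc P)$ act geometrically on a CAT$(0)$ cube complex. Suppose that $S_1\cap P$ and $(S_1\cap P)(S_2\cap P)$ are separable in $P$ for all $P\in\mc P$ and all hyperplane stabilizers $S_1,S_2$. Then the action is virtually special.
\end{theorem}

When a group acts freely on $\tilde Y$ with special quotient, each nontrivial element translates along a combinatorial geodesic \cite{Haglund}, which we call an \textbf{axis}.

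\section{Walls and a Cubulation Criterion}\label{S:walls}

Let $A$ be a set of vertices of $\Gamma$ or of $X$. Write $\dd A$ for the set of edges with exactly one endpoint in $A$, and $\partial A$ for the set of endpoints of those edges. A set of edges that meets every cycle evenly equals $\dd A$ for some $A$, which is unique up to complement. A group preserving $\dd A$ has a subgroup of index at most $2$ preserving $A$.

\begin{definition}
A set $A$ with $\partial A\neq\emptyset$ is a \textbf{wall} if it is preserved by a finitely generated relatively quasiconvex subgroup that is cofinite on $\partial A$. Such a subgroup is a \textbf{wall group} for $A$. The wall is \textbf{convex cocompact} if its wall groups are.
\end{definition}

A wall group has finite index in the stabilizer of $\dd A$. Only finitely many translates of a wall separate two given vertices. A wall in $X$ restricts to a wall in $\Gamma$ unless the restriction is $\emptyset$ or $G$. Families of walls are taken to be closed under complements.

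Two walls \textbf{cross} if all four intersections of their sides are nonempty. If $\partial A$ and $\partial A'$ lie in disjoint connected subgraphs, then $A$ and $A'$ do not cross. Indeed, after taking complements we have $\partial A\subseteq A'$ and $\partial A'\subseteq A$, so no edge leaves the complement of $A\cup A'$.

An element $g$ \textbf{enters} a wall, or a halfspace of a cube complex, $A$ if $g^nx\in A$ and $g^{-n}x\notin A$ for all large $n$. The translates $g^nA$ are then distinct. It follows that the condition does not depend on the vertex $x$, and that the number of translates separating $x$ from $g^nx$ is unbounded. If $g$ enters $A$ and commutes with $q$, then $g$ enters $qA$.

\begin{definition}
A \textbf{test segment} is a geodesic in $X$ of length $40\delta$ with midpoint in $G$. A wall $A$ in $X$ \textbf{cuts} it if the endpoints are on opposite sides of $A$, and $\partial A$ lies in a $6\delta$--quasiconvex set at distance at least $10\delta$ from both endpoints.
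\end{definition}

There are finitely many $G$--orbits of test segments.

\begin{lemma}\label{L:enter}
If every test segment is cut by a wall in a family $\mc W$, then every loxodromic element enters a wall in $\mc W$.
\end{lemma}

\begin{proof}
A loxodromic $g$ has an orbit at finite Hausdorff distance from a bi-infinite geodesic $\gamma$. This geodesic meets $G$, so it contains a test segment $\sigma$. Let $A$ cut $\sigma$, let $S\supseteq\partial A$ be the quasiconvex set, and pick $s\in\sigma\cap S$. Let $y\in\gamma$ lie beyond an endpoint $e$ of $\sigma$, and let $y'\in S$ be nearest to $y$. The point $e$ is not within $\delta$ of $[s,y']$, so it is within $\delta$ of $[y,y']$. Hence $d(y,S)\ge d(y,e)+8\delta$. The two ends of $\gamma$ thus stay on opposite sides of $A$ and diverge from $\partial A$.
\end{proof}

The cocompactness argument below is a version of the one in \cite{HrW}.

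\begin{proposition}\label{P:criterion}
Suppose that each $P_i$ has a geometric virtually special action on a CAT$(0)$ cube complex $\tilde Y_i$. Let $\mc W$ be a $G$--invariant family of walls in $\Gamma$ with finitely many orbits. Suppose that
\begin{enumerate}
\item every wall group meets each $P_i$ in a cubically convex subgroup, and
\item every element of infinite order enters a wall in $\mc W$.
\end{enumerate}
Then $G$ is virtually compact special.
\end{proposition}

\begin{proof}
Let $\tilde Y$ be the CAT$(0)$ cube complex dual to $\mc W$ \cite{Sageev,HrW}. Equivariantly choose connected subgraphs $\Sigma_A\supseteq\partial A$ of $\Gamma$ on which the wall groups are cofinite. Each ball meets finitely many of them. We claim that the sets $\Sigma_A$ of any finite family of pairwise crossing walls meet a common ball of uniformly bounded radius.

These sets intersect pairwise. By the coarse Helly property of quasiconvex sets in a hyperbolic space, some vertex $z$ lies within $r_0=r_0(\delta)$ of every $\Hull(\Sigma_A)$. If $z$ has depth at most $r_0$, the claim follows from Proposition~\ref{P:qc}(2).

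Otherwise all the hulls meet one horoball $B$, which we may take to be based on $P_i$. By Lemma~\ref{L:proj}(2) and Proposition~\ref{P:qc}(2), there is a uniform $r$ with $\pr_B(\Sigma_A)\subseteq\N_r(\Sigma_A)\cap P_i$. The sets $\N_r(\Sigma_A)\cap P_i$ therefore intersect pairwise. They lie in finitely many $P_i$--orbits, and each is cofinite under a cubically convex subgroup. So the image of each under an orbit map to $\tilde Y_i$ lies in a convex subcomplex at uniformly bounded Hausdorff distance from it. Helly's theorem for convex subcomplexes proves the claim.

Thus $\tilde Y$ is finite dimensional, and there are finitely many orbits of families of pairwise crossing walls. A maximal cube is determined by its walls, so the action is cocompact. By (2), a vertex stabilizer has no element of infinite order. It is therefore finite or parabolic, and hence finite because the $P_i$ are virtually torsion-free. So the action is geometric. By (1) and Theorem~\ref{T:special}, Theorem~\ref{T:GM} applies.
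\end{proof}

\section{Walls without Parabolics}\label{S:ubiq}

The goal of this section is to prove Theorem~\ref{T:ubiq} and to push the resulting walls into long fillings.

\begin{hypotheses}\label{H:abelian}
The group $G$ is virtually compact special and every $P_i$ is virtually abelian. A finite index normal subgroup $G_0$ acts freely and cocompactly on a CAT$(0)$ cube complex $\tilde Y$ with special quotient. Using Theorem~\ref{T:special}, we arrange that $G_0$ meets each peripheral subgroup in an abelian group. Fix a $G_0$--equivariant map $f\colon G\to\tilde Y^{(0)}$ and put $y_0=f(1)$.
\end{hypotheses}

\subsection{Sparse families of hyperplanes}
Distances in $\tilde Y$ are combinatorial. Let $\mc V$ be a $G_0$--orbit of hyperplanes, co-oriented equivariantly. Let $\phi_{\mc V}(y)$ be the signed number of members of $\mc V$ crossed by a path from $y_0$ to $y$. Then $\phi_{\mc V}(g):=\phi_{\mc V}(gy_0)$ is a homomorphism $G_0\to\Z$. Members of $\mc V$ do not cross each other, so $\phi_{\mc V}$ is constant on the positive side of the carrier of each $U\in\mc V$. Call this value $\phi_{\mc V}(U)$.

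\begin{lemma}\label{L:nonzero}
After replacing $G_0$ by a finite index subgroup, every nontrivial parabolic $g\in G_0$ has $\phi_{\mc V}(g)\ne0$ for some $\mc V$.
\end{lemma}

\begin{proof}
For each peripheral subgroup $P$, equivariantly choose a convex subcomplex $Z$ on which $P_0=P\cap G_0$ acts cocompactly. Let $\mf u$ be a halfspace whose hyperplane crosses $Z$. The elements $h\in G_0$ for which the hyperplane of $h\mf u$ crosses $Z$ form a finite union of double cosets $P_0t\Stab(\mf u)$, each of which is separable. There are finitely many $G_0$--orbits of pairs $(P,\mf u)$. So there is a finite index $G_1\le G_0$, normal in $G$, that for every pair meets only the double coset $P_0\Stab(\mf u)$.

Let $1\ne g\in P\cap G_1$. It has an axis in $Z$, and it enters a halfspace $\mf u$ whose hyperplane crosses this axis. Any $G_1$--translate of $\mf u$ whose hyperplane crosses the axis equals $q\mf u$ with $q\in P_0$. Since $q$ commutes with $g$, the element $g$ enters $q\mf u$. So all crossings of the axis with this $G_1$--orbit have the same sign.
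\end{proof}

Fix such a $G_0$, and let $n_0$ be the number of $G_0$--orbits of hyperplanes. A family is \textbf{$R$--separated} if distinct members are more than $R$ apart. The point of the next lemma is that $n_0$ does not depend on $R$.

\begin{lemma}\label{L:sparse}
For every $R\ge2$ there are a finite index subgroup $G'\le G_0$ and $G'$--invariant families of hyperplanes $\mc U_1,\dots,\mc U_{n_0}$ so that:
\begin{enumerate}
\item every $G'$--orbit of hyperplanes or of vertices is $R$--separated;
\item each $\mc U_j$ is $R$--separated, and its members are at distance at least $R$ from $y_0$;
\item every nontrivial parabolic element of $G_0$ has a power that enters a halfspace bounded by a member of some $\mc U_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Separability gives a finite index $G_1\lhd G_0$ satisfying (1). We build one family for each $G_0$--orbit $\mc V$. Write $\phi=\phi_{\mc V}$. Choose $d\ge1$ so that $d\Z\subseteq\phi(P\cap G_1)$ for each peripheral subgroup $P$ with $\phi(P\cap G_1)\neq0$. The \emph{type} $\tau(U)$ of $U\in\mc V$ consists of its $G_1$--orbit and the residue of $\phi(U)$ modulo $d$.

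There are finitely many types. For each type $\tau$ choose an integer $a_\tau$ in the corresponding residue class. Do this, and choose a multiple $\ell$ of $d$, so that $0$ and the $a_\tau$ are pairwise more than $2R$ apart modulo $\ell$. Put
\[
\mc U=\{U\in\mc V:\ \phi(U)\equiv a_{\tau(U)}\pmod \ell\}.
\]
This family is invariant under $G_1\cap\phi^{-1}(\ell\Z)$, and its members are at distance at least $R$ from $y_0$. If two members are within $R$ of each other, their $\phi$--values differ by at most $2R$. They then have the same type, so they lie in one $G_1$--orbit and are equal.

Let $g\in P\cap G_1$ have $\phi(g)\ne0$. An axis of $g$ crosses some $U\in\mc V$, so $g$ enters a side of $U$. Choose $q\in P\cap G_1$ with $\phi(q)=a_{\tau(U)}-\phi(U)$. Then $qU$ has the same type as $U$ and lies in $\mc U$. Since $q$ commutes with $g$, the element $g$ enters a side of $qU$. Together with Lemma~\ref{L:nonzero}, this gives (3). Let $G'$ be the intersection of the groups $G_1\cap\phi^{-1}(\ell\Z)$.
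\end{proof}

\subsection{Building a wall from a chamber}
For a halfspace $\mf u$ of $\tilde Y$, let $U=f^{-1}(\mf u)\subseteq G$. The undistorted group $\Stab_{G_0}(\mf u)$ is cofinite on the boundary $\partial U$ of $U$ in $\Gamma$. So there is an $r$, independent of $\mf u$, for which $\Hull(\partial U)\cap G$ lies in the $r$--neighborhood $U'$ of $\partial U$ in $\Gamma$. Define
\[
M_{\mf u}=(U\cup U')\dn .
\]
These sets are uniformly quasiconvex in $X$. Indeed, a geodesic crossing a horoball stays near the vertical rays at its entry and exit points, so $(U')\dn$ is quasiconvex. Moreover, a path can leave $U\dn$ only within distance $1$ of $(\partial U)\dn$. Note also that $d(1,M_{\mf u})\to\infty$ as $d(y_0,\mf u)\to\infty$.

\begin{proof}[Proof of Theorem~\ref{T:ubiq}]
Let $b$ bound the products $(z_+|z_-)_1$. Call a set \emph{small} if any two points of its $2$--neighborhood have Gromov product greater than $b+10\delta$ at $1$. A quasiconvex set is small once its distance from $1$ is large compared with its quasiconvexity constant.

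\textbf{Step 1: data near the base point.}
Choose a finite convex subcomplex $C_0\ni y_0$ so that $M_{\mf u}$ is small for every halfspace $\mf u$ disjoint from $C_0$. The finitely many halfspaces that are disjoint from and adjacent to $C_0$ cover the vertices outside $C_0$. Let $\mc F$ consist of those for which $\N_1(M_{\mf u})$ meets $Z_+$, and let
\[
F=Z_+\setminus\bigcup_{\mf u\in\mc F}\N_1(M_{\mf u}).
\]
Then $F\subseteq(f^{-1}C_0)\dn$. Any two vertical rays in a horoball eventually stay within distance $1$, so $F$ meets each horoball on an infinite coset in a finite set. If $F$ meets a horoball $B$ on a finite coset in an infinite set, then $Z_-\cap B$ is finite, and we add to $F$ some $B_{\ge D}$ that misses $Z_-$. Now $\partial F$ is finite and $F\cap Z_-=\emptyset$. Choose a finite set $M_0\subseteq G$ that contains $1$, meets $M_{\mf u}$ for each $\mf u\in\mc F$, and has $F\subseteq M_0\dn$.

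Let $\kappa$ be a quasiconvexity constant for $M_0$, $M_0\dn$ and all the $M_{\mf u}$. Put $n=n_0+|\mc F|+2$, and let $c$ be given by Lemma~\ref{L:chain}. Everything so far is fixed before $R$, which we now take very large.

\textbf{Step 2: the chamber.}
Apply Lemma~\ref{L:sparse}. Let $\mc U$ be the union of the $\mc U_j$ and of the $G'$--orbits of the hyperplanes bounding members of $\mc F$. The vertices that no member of $\mc U$ separates from $y_0$ span a convex subcomplex $C_Y$, which contains $C_0$. The group $H_C=\Stab_{G'}(C_Y)$ is cofinite on the vertices of $C_Y$ and on $C=f^{-1}(C_Y)$. It is undistorted, and it has no nontrivial parabolic element by Lemma~\ref{L:sparse}(3). So $H_C$ is convex cocompact. In particular, $C$ is quasiconvex in $X$, and there is a $k\geq 1$ so that $C$ meets each peripheral coset in at most $k$ points.

Let $\mc O$ be the set of halfspaces that are disjoint from and adjacent to $C_Y$. They are bounded by members of $\mc U$, they cover the vertices outside $C_Y$, and $\mc F\subseteq\mc O$. If two of them have distant bounding hyperplanes, then neither contains the other, so they are disjoint and distant themselves.

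\textbf{Step 3: clusters.}
Call the nonempty sets $M_{\mf u}$ with $\mf u\in\mc O$, and the sets $hM_0$ with $h\in H_C$, \emph{members}. Two members are \emph{adjacent} if they are at distance at most $1$. We claim that the union of any family of members that is connected under adjacency is $c$--quasiconvex.

Join two members of the family by a shortest chain in the family. By Lemma~\ref{L:chain}, it suffices to show that each ball of radius $c$ meets at most $n$ members of the chain. Suppose first that the center has depth greater than $c$. Each member meeting the ball then contains a vertical ray in one fixed horoball. Such members are pairwise adjacent, so a shortest chain has at most two of them.

Suppose next that the center has depth at most $c$. Each member meeting the ball then contains a point of $G$ within $3c$ of the center. The members fall into at most $n$ classes: one for each $\mc U_j$, one for each orbit coming from $\mc F$, and one for the translates of $M_0$. For large $R$, two distinct members of one class have no points of $G$ within $6c$ of each other. This proves the claim.

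Let $\mc K$ be the connected family generated by $M_0$ under adjacency, and let $H$ be its stabilizer in $H_C$. Let $\Omega$ be the union of $\mc K$, and let $\Omega'$ be the union of the members $M_{\mf u}$ in $\mc K$. Define the $H$--invariant set
\[
A=HF\cup\N_1(\Omega').
\]

\textbf{Step 4: $A$ separates $Z_+$ from $Z_-$.}
Since $M_{\mf u}\in\mc K$ for $\mf u\in\mc F$, we have $Z_+\subseteq A$. Call a member \emph{far} unless it is $M_0$ or $M_{\mf u}$ with $\mf u\in\mc F$. The distance from $1$ to the far members, and to the sets $hM_0\dn$ with $h\ne1$, tends to infinity with $R$. So for large $R$ these sets $hM_0\dn$ are small, and no far member is adjacent to $M_0$. By Step 3, the union of any chain of far members is also small.

Each far member of $\mc K$ is joined by a chain of far members to some $M_{\mf u}$ with $\mf u\in\mc F$. Hence each $x\in A\setminus F$ is linked to a point $z_+\in Z_+$ by at most three small sets whose $2$--neighborhoods meet consecutively. This gives $(x|z_+)_1>b$, so $x\notin Z_-$. Thus $A\cap Z_-=\emptyset$.

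\textbf{Step 5: $A$ is a convex cocompact wall.}
Let $y\in\N_1(\Omega')$ have a neighbor outside $\N_1(\Omega')$. Then $y\notin\Omega'$. So $y$ lies in no member $M_{\mf u}$, since that member would belong to $\mc K$. Hence $y\in C\dn$.

Suppose that $y$ has depth at least $2$ in a horoball $B$. Then $\Omega'$ contains a vertical ray of $B$, so it contains every member $M_{\mf u}$ that does. All but at most $k$ vertical rays of $B$ therefore lie in $\Omega'$, and so $B_{\ge k}\subseteq\N_1(\Omega')$. Thus $y$ has depth at most $k$. As $\partial F$ is finite, it follows that $\partial A\subseteq\N_s(C)\cap\N_s(\Omega)$ for some $s$.

The group $H_C$ is cofinite on $\N_s(C)$. Distinct $H_C$--translates of $\Omega$ are disjoint, so only finitely many come within $s$ of a given vertex. Hence $H$ is cofinite on $\N_s(C)\cap\N_s(\Omega)$, for every $s$. Finally $H\subseteq C\cap\Omega$, and both $C$ and $\Omega$ are quasiconvex, so this set contains $\Hull(H)$ when $s$ is large.
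\end{proof}

\subsection{Pushing walls into long fillings}

\begin{lemma}\label{L:test}
Under Hypotheses~\ref{H:abelian}, the endpoints of every test segment are separated by a convex cocompact wall $A$ for which $\Hull(\partial A)$ is at distance at least $16\delta$ from both endpoints.
\end{lemma}

\begin{proof}
Let $e_\pm$ be the endpoints and let $\beta(x)=(x|e_+)_{e_-}$. Put $Z_+=\{\beta\ge20\delta\}$ and $Z_-=\{\beta\le18\delta\}$. Then $(z_+|z_-)_{e_-}\le19\delta$, so Theorem~\ref{T:ubiq} gives a wall $A$. On $\partial A$ we have $17\delta\le\beta\le21\delta$. Since $(x|e_-)_{e_+}=40\delta-\beta(x)$, any two points of $\partial A$ have Gromov product at least $16\delta$ at each of $e_\pm$.
\end{proof}

\begin{proposition}\label{P:long}
Under Hypotheses~\ref{H:abelian}, all sufficiently long peripherally finite fillings of $G$ are virtually compact special.
\end{proposition}

\begin{proof}
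Choose a wall from Lemma~\ref{L:test} for one test segment in each orbit. The hulls of their boundaries have depth at most some $D$. Take a filling as in Theorem~\ref{T:fill} that is $(D+1000\delta)$--long. Let $A$ be one of the walls, with test segment $\sigma$ and wall group $H$, and let $S=\Hull(\partial A)$.

A geodesic with endpoints in $S$ projects to a $10\delta$--local geodesic in $\bar X$. By \cite[III.H.1.13]{BH}, the projection is a $(3,2\delta)$--quasigeodesic at Hausdorff distance at most $3\delta$ from a geodesic. Suppose that $x,y\in S$, $k\in K$ and $d(x,ky)\le100\delta$. Then $d(x,y)\le306\delta$, so $d(y,ky)\le406\delta$ and $k=1$. Thus the translates $kS$ are pairwise more than $100\delta$ apart.

A cycle in $\bar X$ of length at most $20\delta$ that meets $\pi(\dd A)$ lifts to a cycle in $X$, and the lift meets only one translate of $S$. So it meets $\pi(\dd A)$ evenly, and $\pi(\dd A)=\dd\bar A$ for some $\bar A$. We have $\Hull(\partial\bar A)\subseteq\N_{3\delta}(\pi S)$, and $\pi(H)$ is cofinite on this neighborhood. So $\bar A$ is a convex cocompact wall. The segment $\sigma$ is at least $60\delta$ from every $kS$ with $k\ne1$. Hence $\bar A$ separates the endpoints of $\pi\sigma$, and $\Hull(\partial\bar A)$ is at least $13\delta$ from them.

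Every test segment of $\bar X$ lifts to one of $X$, so it is cut by a translate of one of these finitely many walls. All elements of $\bar G$ of infinite order are loxodromic. Now apply Lemma~\ref{L:enter} and Proposition~\ref{P:criterion}, with each $\tilde Y_i$ a point.
\end{proof}

\section{Undoing a Dehn Filling}\label{S:undo}

\subsection{Lifting walls}

\begin{hypotheses}\label{H:lift}
Let $D\ge40\delta$. Let $\pi\colon G\to\bar G$ be a $(D+1000\delta)$--long filling with $K\cap P_i=N_i$, where $\delta$ is a hyperbolicity constant for both $X$ and $\bar X$. Each $N_i$ is trivial or has finite index in $P_i$. The group $\bar G$ is virtually compact special, and each $P_i/N_i$ is virtually abelian.
\end{hypotheses}

Call a peripheral subgroup, or its horoball in $X$ or $\bar X$, \textbf{filled} if its image in $\bar G$ is finite. Given a convex cocompact wall $\bar A$ in $\bar X$, let $\bar S$ be the union of $\Hull(\partial\bar A)$ with each $\bar B_{\ge D}$ that it meets, where $\bar B$ ranges over the filled horoballs. The \textbf{pieces} are the $100\delta$--components of $\pi^{-1}(\bar S)$.

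\begin{lemma}\label{L:lift}
Each piece $S$ is $6\delta$--quasiconvex. The edges of $\dd(\pi^{-1}\bar A)$ in $S$, if there are any, form the set $\dd A$ for a wall $A$ in $X$. This wall has a wall group $H$ that preserves $S$ and is cofinite on the part of $S$ of depth at most $d$, for every $d$. If $P$ is peripheral and $H\cap P$ is infinite, then $P$ is filled and $H\cap P$ has finite index in $P$.
\end{lemma}

\begin{proof}
The set $\bar S$ is $4\delta$--quasiconvex, because the added horoballs are convex. Let $x,y\in\pi^{-1}(\bar S)$ with $d(x,y)\le100\delta$. Suppose that $y$ has depth at most $D+1000\delta$, or lies deeper in an unfilled horoball, whose stabilizer in $K$ is trivial. Then $[x,y]$ projects to a geodesic, so it lies in $\N_{4\delta}(\pi^{-1}\bar S)$. In the remaining case, $x$ and $y$ lie in a convex set $B_{\ge D}\subseteq\pi^{-1}(\bar S)$. Lemma~\ref{L:local} now gives the first statement.

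A cycle of length at most $20\delta$ meets at most one piece. So the edges of $\dd(\pi^{-1}\bar A)$ in $S$ meet every cycle evenly, and they form a set $\dd A$. A wall group $\bar H$ of $\bar A$ is cofinite on each bounded depth part of $\bar S$, because the added horoballs have finite levels. The group $\pi^{-1}(\bar H)$ permutes the pieces. Let $H$ be the subgroup preserving both $S$ and $A$. It is cofinite on each bounded depth part of $S$, and hence on $\partial A$. As $S$ is quasiconvex, $H$ is relatively quasiconvex.

If $H\cap P$ is infinite, then $S$ goes arbitrarily deep into the horoball $B$ of $P$. Since $\Hull(\partial\bar A)$ has bounded depth, $B$ is filled and $B_{\ge D}\subseteq S$. So $H\cap P$ is cofinite on a level of $B$, and it has finite index in $P$. Finally, $H$ is finitely generated by Proposition~\ref{P:qc}.
\end{proof}

\begin{proposition}\label{P:enough}
Under Hypotheses~\ref{H:lift}, every test segment in $X$ is cut by a wall as in Lemma~\ref{L:lift}.
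\end{proposition}

\begin{proof}
The image of a test segment $\sigma$ is a test segment, so Lemma~\ref{L:test} provides a wall $\bar A$ for it. Since $D\ge40\delta$, the set $\bar S$ is at least $16\delta$ from the endpoints of $\pi\sigma$. The segment $\sigma$ has an odd number of edges in $\dd(\pi^{-1}\bar A)$, and it meets only one piece. The wall of that piece cuts $\sigma$.
\end{proof}

\begin{definition}
The pair $(G,\mc P)$ has \textbf{special fillings} if it satisfies the conclusion of Theorem~\ref{T:Ein}(2).
\end{definition}

\begin{proposition}\label{P:deeper}
For every relatively hyperbolic group pair there is a finite set $\mf B\subseteq G\setminus\{1\}$ with the following property. If a peripherally finite filling $G(M_1,\dots,M_m)$ with $M_i\cap\mf B=\emptyset$ is virtually compact special, then every peripherally finite filling $G(N_1,\dots,N_m)$ with $N_i\le M_i$ is hyperbolic and virtually compact special. In particular, $(G,\mc P)$ has special fillings.
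\end{proposition}

\begin{proof}
Take $\mf B$ from Theorem~\ref{T:fill} with $R=1040\delta$. Both fillings are then $R$--long, and $\delta$ is a hyperbolicity constant for both cusped spaces. So the filling $G(N_1,\dots,N_m)\to G(M_1,\dots,M_m)$ satisfies Hypotheses~\ref{H:lift} with $D=40\delta$. The group $G(N_1,\dots,N_m)$ has finite peripheral subgroups, so it is hyperbolic. Apply Proposition~\ref{P:enough}, Lemma~\ref{L:enter} and Proposition~\ref{P:criterion} to it.
\end{proof}

\subsection{Extending peripheral hyperplanes}
The lifted walls detect loxodromic elements. To detect parabolic elements, we lift a wall with a prescribed pattern at one cusp and then keep a single sheet of the lift.

\begin{proposition}\label{P:extend}
Suppose that $(G,\mc P)$ has special fillings, and that each $P_i$ acts freely and cocompactly on a CAT$(0)$ cube complex $\tilde Y_i$ with special quotient. Let $P=P_i$, let $\mf u$ be a halfspace of $\tilde Y_i$ with stabilizer $Q$, and let $y_0$ be a vertex. Suppose that $\mf h=\{g\in P:gy_0\in\mf u\}$ is neither empty nor $P$.

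Then there is a wall $A$ in $\Gamma$ with $A\cap P=\mf h$ and with a wall group $H$ having the following property. If $P^*$ is peripheral and $H\cap P^*$ is infinite and of infinite index in $P^*$, then there is an $h\in G$ so that $P^*=hPh^{-1}$ and $H\cap P^*$ is commensurable with $hQh^{-1}$.
\end{proposition}

\begin{proof}
Take $\delta$ as in Theorem~\ref{T:fill}, and put $t=\theta(0)+13\delta$ and $D=t+40\delta$. Since the $P_j$ are finitely presented, so is $G$ \cite{Osin06}. Thus cycles of some bounded length $\ell$ generate $H_1(\Gamma;\Z/2)$. Let $V$ be the boundary of $\mf h$ in the Cayley graph of $P$. The finitely generated group $Q$ is cofinite on $V$, so $V$ has a single $k_0$--component for some $k_0$.

The constants $k_1,k_2,k_3$ below depend only on $\delta$, so we may fix $\Lambda>k_0+2k_3+\theta(\ell)$ in advance.

\textbf{Step 1: a pattern on the cusp.}
Since $Q$ is separable, there is a finite index subgroup $P'\le P$ containing $Q$ so that $d(V,qV)>\Lambda$ for $q\in P'\setminus Q$. Call the sets $qV$ with $q\in P'$ the \emph{sheets}, and let $W$ be their union. The sheets are the $k_0$--components of $W$. In the Cayley graph of $P$, the disjoint union of the sets $q\,\dd\mf h$, for $q\in P'/Q$, equals $\dd\mf a$ for some $\mf a\subseteq P$. This set $\mf a$ has boundary $W$ and is preserved by a finite index subgroup of $P'$.

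The $P_j$ are residually finite and $G$ has special fillings. So there is a peripherally finite filling satisfying Hypotheses~\ref{H:lift} for which $N_i\le P'$ preserves $\mf a$. Let $B$ be the horoball on $P$, and use bars for images under $\pi$.

\textbf{Step 2: a wall in the filling.}
Write $\pr=\pr_{\bar B}$. By Lemma~\ref{L:proj}(1), if $a\in\bar{\mf a}$ and $a'\in\bar P\setminus\bar{\mf a}$, then both points are within $\theta(d(a,a'))$ of $\bar W$. Put $k_1=\theta(\theta(0))$. Choose $D'\ge D$ so that level $D'$ of $\bar B$ is a complete graph, and define
\begin{align*}
Z_+&=(\bar{\mf a}\times[0,D'])\cup\{x\notin\bar B:\ \pr x\in\bar{\mf a},\ d(\pr x,\bar W)>k_1\},\\
Z_-&=(\bar B\setminus Z_+)\cup\{x\notin\bar B:\ \pr x\notin\bar{\mf a},\ d(\pr x,\bar W)>k_1\}.
\end{align*}
By Lemma~\ref{L:proj}(2), every geodesic from $Z_+$ to $Z_-$ passes within $\theta(0)$ of the finite set $\bar P\times[0,D']$. So Theorem~\ref{T:ubiq} gives a convex cocompact wall $\bar A$ containing $Z_+$ and missing $Z_-$.

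The edges of $\dd\bar A$ in $\bar B$ have their endpoints within distance $2$ of a vertical ray below $\bar W$. For any other edge of $\dd\bar A$, either one endpoint projects within $k_1$ of $\bar W$, or the two projections are on opposite sides of $\bar{\mf a}$. By Lemma~\ref{L:proj}(3), in both cases the projections are boundedly close to $\bar W$. Lemma~\ref{L:proj}(3) and (4) now give a constant $k_2$ so that
\begin{equation}\label{E:near}
\text{each point of $\Hull(\partial\bar A)$ within $t$ of $\bar P$ is within $k_2$ of $\bar W$.}
\end{equation}

\textbf{Step 3: the lift.}
Since $\partial\bar A\supseteq\bar W\times[0,D]$, one piece $S$ contains both $B_{\ge D}$ and $W\times[0,D]$. Let $\hat A$ and $\hat H$ be its wall and wall group from Lemma~\ref{L:lift}. After taking a complement, $\hat A\cap P=\mf a$. The group $\hat H$ is cofinite on $S_0=\N_{6\delta}(S)\cap G$.

Let $x\in S_0$. A geodesic from $x$ to $S\cap B$ lies in $\N_{13\delta}(S)$, so $\pr_Bx$ is within $t$ of a point $z\in S$ by Lemma~\ref{L:proj}(2). As $t<D$, we have $\pi z\in\Hull(\partial\bar A)$. By \eqref{E:near} and Lemma~\ref{L:proj}(1), the point $\pi(\pr_Bx)$ is within $k_3=\theta(t+k_2)$ of $\bar W$ in the Cayley graph of $\bar P$. Lifting a path, we find that $\pr_Bx$ is within $k_3$ of $W$, and so of exactly one sheet.

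\textbf{Step 4: keeping one sheet.}
The group $\hat H\cap P$ preserves $\mf a$, so it permutes the sheets. Hence each horoball $hB$ with $h\in\hat H$ has well defined sheets $hqV$. Each $x\in S_0$ selects one of them, namely the one within $k_3$ of $\pr_{hB}x$. Write $x\sim y$ if $x$ and $y$ select the same sheet in every such horoball. This is an $\hat H$--invariant equivalence relation on $S_0$. By the choice of $\Lambda$ and Lemma~\ref{L:proj}(3)--(5), for $x,y,z\in S_0$:
\begin{enumerate}
\item[(a)] if $d(x,y)\le\ell$, then $x\sim y$;
\item[(b)] if $x\sim y$ and $z\in[x,y]$, then $z\sim x$;
\item[(c)] if $x,y$ lie in a horoball $B^*$, then they select the same sheet in every $hB\ne B^*$.
\end{enumerate}
By (c), $V$ lies in one class $\Sigma$, and $\Sigma\cap W=V$. By (a), the edges of $\Gamma$ that lie in $\dd\hat A$ and have endpoints in $\Sigma$ meet every cycle of $\Gamma$ evenly. So they form a set $\dd A$, and we may take $A\cap P=\mf h$.

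Let $H\le\hat H$ be the subgroup preserving $\Sigma$ and $A$. It has index at most $2$ in $\Stab_{\hat H}(\Sigma)$, so it is cofinite on $\Sigma$. By (b), $\Hull(HV)\cap G\subseteq\Sigma$, so $H$ is relatively quasiconvex.

Suppose that $H\cap P^*$ is infinite, and let $B^*$ be the horoball of $P^*$. Then $\hat H\cap P^*$ has finite index in $P^*$. Some geodesic between points of $HV$ enters $B^*$, so there is an $x\in\Sigma\cap B^*$. An element $g\in\hat H\cap P^*$ preserves $\Sigma$ exactly when $gx\sim x$. By (c), this always holds if $B^*\notin\hat HB$. If $B^*=hB$, it holds exactly when $g$ preserves the sheet $hqV$ selected by $x$. The stabilizer of that sheet in $P^*$ is commensurable with $hqQ(hq)^{-1}$. This proves the last assertion, and $H$ is finitely generated by Proposition~\ref{P:qc}.
\end{proof}

\subsection{From special fillings to specialness}

\begin{theorem}\label{T:fillings to special}
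If $(G,\mc P)$ has special fillings and every $P_i$ is virtually compact special, then $G$ is virtually compact special.
\end{theorem}

\begin{proof}
We first reduce to the case where every $P_i$ is compact special. Choose a long, virtually compact special, peripherally finite filling $\bar G$ whose kernels $N_i$ are compact special. Let $G'$ be the preimage of a torsion-free normal subgroup of finite index in $\bar G$. Then $G'\cap P_i=N_i$, so $G'$ is hyperbolic relative to finitely many conjugates of the $N_i$. A filling of $G$ with kernels $N_i'\le N_i$ contains, with finite index, the filling of $G'$ along the corresponding conjugates of the $N_i'$. So $G'$ has arbitrarily long peripherally finite fillings that are virtually compact special. By Proposition~\ref{P:deeper} it has special fillings, and we replace $G$ by $G'$.

Apply Proposition~\ref{P:enough} to a long, virtually compact special, peripherally finite filling. With Lemma~\ref{L:enter}, it gives finitely many orbits of walls with full wall groups so that every loxodromic element enters one of them. Each nontrivial element of $P_i$ enters a halfspace of $\tilde Y_i$, and there are finitely many orbits of halfspaces. So Proposition~\ref{P:extend} gives finitely many more orbits of walls so that every nontrivial parabolic element enters one of them. All the wall groups meet each $P_i$ in a cubically convex subgroup. Proposition~\ref{P:criterion} completes the proof.
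\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:undo}]
Take $\mf B$ from Proposition~\ref{P:deeper}. The group $G(N_1,\dots,N_m)$ is hyperbolic relative to the groups $P_i/N_i$. Its peripherally finite fillings with kernels in $M_i/N_i$ are peripherally finite fillings of $G$ with kernels in $M_i$. By Proposition~\ref{P:deeper} it has special fillings, so Theorem~\ref{T:fillings to special} applies.
\end{proof}

\section{A Relatively Hyperbolic Quasiconvex Hierarchy Theorem}\label{S:hier}

A peripheral subgroup need not be elliptic in a splitting, in which case the splitting does not descend to long peripherally finite fillings. We therefore fill only the elliptic part of each peripheral subgroup at first. Fillings adapted to a splitting are used in a similar way in \cite[Chapter 15]{Wise} and \cite{OR}.

\begin{proposition}\label{P:combine}
Let $(G,\mc P)$ have residually finite peripheral subgroups and a peripherally separable quasiconvex hierarchy of length $1$. If the vertex groups, with their induced peripheral structures, have special fillings, then so does $G$.
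\end{proposition}

\begin{proof}
Let $T$ be the Bass--Serre tree. By residual finiteness and peripheral separability, there are finite index subgroups $P_i'\lhd P_i$ with the following properties.
\begin{itemize}
\item They avoid the set $\mf B$ of Proposition~\ref{P:deeper}.
\item They satisfy the conditions of Theorem~\ref{T:wide} for each of the finitely many edge and vertex groups.
\item The kernels they induce in each vertex group lie in the subgroups given by the definition of special fillings.
\end{itemize}
Let $N_i\lhd P_i$ be generated by the elements of $P_i'$ that fix a vertex of $T$. Then $P_i'/N_i$ is the fundamental group of the graph $P_i'\backslash T$. So $P_i/N_i$ is virtually free, and $\bar G=G(N_1,\dots,N_m)$ is hyperbolic \cite{Osin06}.

The kernel $K$ is generated by elliptic elements, so $K\backslash T$ is a tree. Thus $\bar G$ splits, and its edge and vertex groups are the images of those of $G$. Since $N_i\le P_i'$, Theorem~\ref{T:wide} applies to this filling. The subgroups $N_i$ and $P_i'$ induce the same kernels in each vertex group, so the images of the vertex groups are virtually compact special. The images of the edge groups are finitely generated and relatively quasiconvex. Finitely generated subgroups of virtually free groups are undistorted, so these images are quasiconvex in $\bar G$ by Proposition~\ref{P:qc}.

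By Theorem~\ref{T:Wise}, $\bar G$ is virtually compact special. Theorem~\ref{T:Ein}(2), applied to $\bar G$, gives finite index subgroups $M_i\lhd P_i$ with $N_i\le M_i\le P_i'$ for which $G(M_1,\dots,M_m)$ is virtually compact special. Now apply Proposition~\ref{P:deeper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
\textbf{(3) implies (2).} By Observation~\ref{O:full}, each edge or vertex group either contains a given peripheral subgroup or meets it in a finite group. The peripheral subgroups are residually finite, so the hierarchy is peripherally separable.

\textbf{(2) implies (1).} We may assume that $G$ itself has the hierarchy. Each vertex group is relatively hyperbolic, and its splitting is quasiconvex and peripherally separable for the induced structure. The terminal groups have special fillings by Theorem~\ref{T:Ein}(2). By Proposition~\ref{P:combine} and induction, so does $G$. Apply Theorem~\ref{T:fillings to special}.

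\textbf{(1) implies (3).} We may assume that $G$ is compact special, and so torsion-free. The peripheral subgroups are virtually compact special by Theorem~\ref{T:special}. By Theorem~\ref{T:Ein}(2), there is an arbitrarily long peripherally finite filling $G(M_1,\dots,M_m)$ that is virtually compact special. Put $N_i=1$ if $P_i$ is virtually abelian, and $N_i=M_i$ otherwise. By Theorem~\ref{T:undo}, the filling $G(N_1,\dots,N_m)$ satisfies Hypotheses~\ref{H:lift}.

Proposition~\ref{P:enough} and Lemma~\ref{L:enter} give finitely many orbits of walls in $X$ so that every loxodromic element enters one of the walls. The stabilizer $H_A$ of each wall $A$ is full and relatively quasiconvex, hence separable. It meets every virtually abelian peripheral subgroup trivially.

Equivariantly choose connected subgraphs $\Sigma_A\supseteq\partial A$ on which the $H_A$ are cofinite. By separability, there is a finite index $G_0\lhd G$ so that, for every wall $A$:
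\begin{itemize}
\item if $g\in G_0$ and $g\Sigma_A$ meets $\Sigma_A$, then $g\in H_A$;
\item if $P$ is peripheral and $H_A\cap P\neq1$, then $G_0\cap P\le H_A$.
\end{itemize}
No two walls in one $G_0$--orbit cross. So the $G_0$--orbits of walls are dual to $G_0$--trees $T_1,\dots,T_n$, with edge stabilizers $G_0\cap H_A$. The boundaries of the walls have bounded depth, so a sufficiently deep part of each horoball lies on one side of every wall. Hence the peripheral subgroups of $G_0$ are elliptic in every $T_j$.

Split $G_0$ using $T_1$, split the resulting vertex groups using $T_2$, and so on. Suppose inductively that a vertex group $V$ is undistorted, and that it contains each peripheral subgroup of $G_0$ that it meets nontrivially. Being finitely generated, $V$ acts cocompactly on a subtree of the next tree. The new edge groups have the form $V\cap H_A$. They too contain each peripheral subgroup of $G_0$ that they meet nontrivially, and they are undistorted by Proposition~\ref{P:qc}. The new vertex groups are then undistorted, and they satisfy the inductive hypothesis by the argument for Observation~\ref{O:full}.

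The resulting hierarchy is quasiconvex and fully $\mc P_0$--elliptic, and its edge groups meet virtually abelian peripheral subgroups trivially. A terminal group is elliptic in every $T_j$, so it has no loxodromic element. It is therefore trivial or parabolic, and in the second case it is a peripheral subgroup of $G_0$.

Finally, a full relatively quasiconvex subgroup of a compact special relatively hyperbolic group is malnormal in some finite index subgroup containing it \cite[Section 7.3]{Ein}. Choose such a subgroup for each of the finitely many edge groups, and pass to a finite index normal subgroup of $G_0$ contained in all of them. The induced hierarchy is malnormal and keeps the other properties.
\end{proof}

\section{The Malnormal Special Quotient Theorem for Long Fillings}\label{S:msqt}

\begin{proof}[Proof of Theorem~\ref{T:msqt}]
Let $\mf B_0$ be a finite set for which Theorem~\ref{T:undo} holds and which is large enough for Theorem~\ref{T:fill}. By Theorem~\ref{T:Ein}(2), there is a peripherally finite filling $G(M_1,\dots,M_m)$ that avoids $\mf B_0$ and is virtually compact special. Let $I$ be the set of indices $i$ for which $P_i$ is virtually abelian. Put $\dot P_i=P_i$ for $i\in I$, and $\dot P_i=M_i$ otherwise.

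Let $G_1$ be the filling with trivial kernels for $i\in I$ and kernels $M_i$ for $i\notin I$. It is virtually compact special by Theorem~\ref{T:undo}, and it is hyperbolic relative to virtually abelian groups. By Proposition~\ref{P:long}, there is a finite set $\mf B_1\subseteq G_1\setminus\{1\}$ so that all peripherally finite fillings of $G_1$ avoiding $\mf B_1$ are virtually compact special. For $i\in I$, the group $P_i$ embeds in $G_1$. Let $\mf B$ consist of $\mf B_0$ together with the finitely many elements of $\bigcup_{i\in I}P_i$ that map into $\mf B_1$.

Let $N_i\le\dot P_i$ be normal in $P_i$ and avoid $\mf B$. Then $G(N_1,\dots,N_m)$ is hyperbolic relative to the groups $P_i/N_i$. If it is virtually compact special, then so are they, by Theorem~\ref{T:special}.

Conversely, suppose that every $P_i/N_i$ is virtually compact special. For $i\in I$, the group $P_i/N_i$ is residually finite, so some finite index $M_i'\lhd P_i$ contains $N_i$ and avoids $\mf B$. For $i\notin I$, put $M_i'=M_i$. Then $G(M_1',\dots,M_m')$ is a peripherally finite filling of $G_1$ avoiding $\mf B_1$, so it is virtually compact special. It is also a filling of $G$ avoiding $\mf B_0$, and $N_i\le M_i'$ for all $i$. By Theorem~\ref{T:undo}, $G(N_1,\dots,N_m)$ is virtually compact special.
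\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:powers}]
Quotients of finitely generated virtually abelian groups are virtually compact special, which gives (1). For (2), the maximal cyclic subgroup $P$ containing $g$ is malnormal and quasiconvex, so $G$ is hyperbolic relative to $P$. The subgroups $\langle g^n\rangle\lhd P$ avoid any given finite set once $n$ is large. By (1) and Theorem~\ref{T:fill}, the quotient is then virtually compact special, hence residually finite, and $g$ has order $n$ in it.
\end{proof}

\end{document}
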